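\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,times}
\usepackage[colorlinks=true]{hyperref}

\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}
\def\PP{\mathbb{P}}
\def\G{\mathbb{G}}
\def\T{\mathbb{T}}
\def\SS{\mathbb{S}}
\def\gm{\mathbb{G}_m}
\def\OO{\mathcal{O}}
\def\CC{\mathcal{C}}
\def\H{\mathrm{H}}
\def\Spec{\mathrm{Spec}}
\def\Hom{\mathrm{Hom}}
\def\Sm{\mathrm{Sm}}
\def\Nis{\mathrm{Nis}}
\def\Cor{\mathrm{Cor}}
\def\Fr{\mathrm{Fr}}
\def\SH{\mathbf{SH}}
\def\Deff{\mathrm{D}^{\mathrm{eff}}}
\def\DMeff{\mathrm{DM}^{\mathrm{eff}}}
\def\1{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{{\bf Cancellation for Milnor-Witt correspondences over a base scheme}}
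\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the cancellation theorem for effective Milnor-Witt motives, Voevodsky motives and framed motives over every noetherian base of dimension at most one, including the integers.
We also show that it fails from dimension two on.
\end{abstract}

\begin{footnotesize}
\setcounter{tocdepth}{1}
\tableofcontents
\end{footnotesize}

\section{Introduction}

Finite Milnor-Witt correspondences refine Voevodsky's finite correspondences by symmetric bilinear forms.
Fasel and {\O}stv{\ae}r \cite{FO} proved that the Tate twist is fully faithful on the resulting effective motives over an infinite perfect field of characteristic different from $2$.
We ask over which base schemes this remains true.
The answer is given by Theorems \ref{thm:main} and \ref{thm:counter}.

\begin{thm*}
Let $S$ be a separated noetherian scheme of finite Krull dimension.
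Let $\Deff(\CC)$ be the category of effective motives built from finite Milnor-Witt, finite, or framed correspondences over $S$, and consider the map
\begin{equation}\label{eq:cancel}
\Hom_{\Deff(\CC)}(\mathscr C,\mathscr D)\to\Hom_{\Deff(\CC)}(\mathscr C(1),\mathscr D(1)).
\end{equation}
\begin{itemize}
\item[(1)] If $\dim S\leq 1$, then \eqref{eq:cancel} is an isomorphism for all $\mathscr C$ and $\mathscr D$.
\item[(2)] If $\dim S\geq 2$, there are an open subscheme $S'\subset S$ and an \'etale $S'$-scheme $V$ such that \eqref{eq:cancel} is not surjective for $\mathscr C=M(S')$ and $\mathscr D=M(V)[2]$.
In the Milnor-Witt case we assume for this part that $S$ is essentially smooth over a field or a Dedekind domain.
\end{itemize}
\end{thm*}

Thus cancellation holds over $\Z$ and over all curves, singular or not, and it fails over the affine plane.
Part (1) holds more generally for the correspondences attached to any commutative motivic ring spectrum.

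Voevodsky \cite{Voe10} proved cancellation for presheaves over any noetherian base, and for motives over perfect fields.
Besides \cite{FO} and \cite{MW}, his method has been adapted to framed correspondences \cite{AGP}, \cite[Theorem 3.5.8]{EHKSY1}, to cohomological correspondences \cite{DK}, and to finite flat correspondences \cite{Bac21}.
Imperfect fields are reached by Druzhinin's strict homotopy invariance theorem \cite{Dru}; see also \cite{Gar} after inverting the characteristic.
All these results on motives are over fields.
They rest on strict homotopy invariance, which fails over every base of positive dimension \cite{DKO}.

The closest earlier work over a base is that of Druzhinin, Kolderup and {\O}stv{\ae}r \cite{DKO}.
They describe motivic localization in dimension one by henselizing along the special fiber, and they pose the problem of reconstructing $\SH^{\mathrm{eff}}(S)$ from framed correspondences.
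Our \S\ref{sec:local} follows their ideas and those of \cite{Dru}, with proofs included.
The new step in (1) is cancellation on the generic fiber of the henselization, where Voevodsky's divisors are no longer controlled by degrees.
We control them by extending correspondences to slightly wider annuli.
Such overconvergence is familiar from rigid geometry, where Ayoub has proved a cancellation theorem \cite{Ayo15}.
Part (2) uses a surface singularity whose resolution graph contains a loop.
Loops of this kind produce negative $K$-theory \cite{Wei}, and Ayoub used a normal surface to disprove Morel's connectivity conjecture over a base \cite{Ayo06}.

The one input from a preprint is \cite{Dru}.
It is needed only in (1), and only if $S$ has an imperfect residue field.

\subsection*{Notation}

Base schemes are separated, noetherian and of finite dimension, and $\Sm_S$ denotes the smooth separated $S$-schemes of finite type.
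Cohomology is Nisnevich cohomology unless stated otherwise.
Presheaves are extended by colimits to essentially smooth schemes.
Throughout, $\CC$ is one of the following symmetric monoidal categories with the same objects as $\Sm_S$.
\begin{itemize}
\item[(E)] The category $\Cor^E_S$ of a commutative ring spectrum $E\in\SH(S)$ \cite[\S4]{EHKSY2}.
Here $\Cor^E_S(X,Y)$ is the colimit of the groups $[\1_T,p^!E_X]$, taken over closed subschemes $T\subset X\times Y$ with $p\colon T\to X$ finite.
\item[(V)] The category $\Cor_S$ of finite correspondences \cite{Voe10}, \cite[\S9]{CD}.
\item[(F)] The $\infty$-category of framed correspondences \cite[\S3.2]{EHKSY1}.
\end{itemize}
Milnor-Witt correspondences are case (E) for $\H\widetilde\Z$, the zeroth truncation of the sphere in the effective homotopy $t$-structure \cite{Bac22}.
If $S$ is essentially smooth over a perfect field of characteristic different from $2$, these are the correspondences of Calm\`es and Fasel \cite{EHKSY2}.
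Each $\CC$ receives a symmetric monoidal functor from framed correspondences; see \cite[\S5.3]{EHKSY1} and \cite[\S4]{EHKSY2}.

A presheaf on $\CC$ is a presheaf of spectra taking sums to products.
In cases (E) and (V) this is the same as a complex of presheaves with transfers.
We write $c(Y)$ for the presheaf represented by $Y$, which is group completed in case (F).
Its sections make sense on any noetherian $S$-scheme and commute with affine pro-\'etale limits.
Over a henselian local scheme, a correspondence is a sum of correspondences with local support, and these lift uniquely to Nisnevich neighborhoods in the target.
By the usual argument, Nisnevich localization $L_{\Nis}$ therefore commutes with forgetting transfers.
So do the Suslin complex $C_*$ and the motivic localization $L$.
The $\A^1$-invariant Nisnevich sheaves on $\CC$ form $\Deff(\CC)$, and $M(Y)=Lc(Y)$.
In case (V) we write $\DMeff(S)$.
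Affine schemes suffice to describe Nisnevich sheaves, so in \S\S\ref{sec:divisors}--\ref{sec:main} we restrict presheaves to affine schemes.
``Local'' always refers to the Nisnevich topology when applied to an equivalence or a vanishing statement.

Let $\G=(\gm,1)$ and $\T=\A^1/\gm\simeq\G[1]$, so that $\mathscr C(1)=\G\otimes\mathscr C[-1]$.
We write $\Omega F(X)$ for the fiber of $1^*\colon F(\gm\times X)\to F(X)$.
Let $\iota$ be the identity of $\gm$ minus the constant map $1$.
It is the projector onto $\G$.

\subsection*{Outline of the paper}

In \S\ref{sec:divisors} we cut correspondences by Cartier divisors and prove two injectivity lemmas.
Cancellation for correspondences on henselian annuli is proved in \S\ref{sec:annuli}.
In \S\ref{sec:local} we compare Suslin complexes with motivic localizations, and in \S\ref{sec:main} we deduce the embedding theorem.
The counterexample is in \S\ref{sec:counter}, which is independent of \S\S\ref{sec:divisors}--\ref{sec:main}.

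\section{Cartier divisors and correspondences}\label{sec:divisors}

\subsection{Cutting by a divisor}

Let $C\to U$ be a smooth curve with a trivialization of $\Omega^1_{C/U}$ and a map to $Y$.
If $g\in\OO(C)$ and $V(g)$ is finite over $U$, then $V(g)$ is syntomic and framed over $U$.
We write $\langle g\rangle\colon U\to Y$ for this correspondence.

Let $P\to\gm\times X$ be \'etale, and let $t$ be the coordinate of $\gm$.
Let $\alpha\colon P\to\gm\times Y$ be a correspondence with support $T$, and let $f\in\OO(T)^\times$ be the coordinate of the target $\gm$.
Put
\[
T_n:=V(t^n-f)\subset T.
\]
When $T_n$ is finite over $X$, we define $\rho_n(\alpha)\colon X\to Y$ following \cite{Voe10}.
\begin{itemize}
\item[(E)] Let $q\colon T\to X$ be the projection.
Purity for $P\to X$ and the form $dt$ turn $\alpha$ into a map $\T\otimes\1_T\to q^!E_X$.
Compose it with the map $T/(T-T_n)\to\T$ given by $t^n-f$.
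By localization this is a Borel-Moore class on $T_n$, which we push forward to $X\times Y$.
\item[(V)] View $\alpha$ as a relative one-cycle over $X$, intersect it with the divisor of $t^n-f$, and push forward \cite[\S3]{Voe10}.
\item[(F)] The hypersurface $T_n$ is syntomic over $X$.
It is framed by its equation, by $dt$, and by the framing of $\alpha$.
\end{itemize}
Each construction applies equally to an open and closed part of $T_n$ that is finite over $X$.
We may therefore allow $P$ to be an affine noetherian limit of \'etale schemes $P_i$.
Indeed, if $T_n$ is finite over $X$, it maps by a flat closed immersion to its analogue over $P_i$ for large $i$.

\begin{lem}\label{lem:rho}
The operation $\rho_n$ has the following properties.
\begin{itemize}
\item[(1)] It is additive and commutes with base change in $X$.
It is unchanged by restriction along a pro-\'etale map $P'\to P$ that is an isomorphism over $T_n$.
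\item[(2)] For every correspondence $\beta$ we have $\rho_n(\alpha\times\beta)=\rho_n(\alpha)\times\beta$.
\item[(3)] If $\alpha$ is the graph of a unit $g$ on $P$, then $\rho_n(\alpha)=\langle t^n-g\rangle$.
\end{itemize}
In case (F) these are natural equivalences of maps between presheaves of spaces of correspondences, compatible with sums.
\end{lem}
\begin{proof}
Case (F) is immediate from the construction.
Case (V) follows from the compatibility of the intersection with base change, products and push-forward \cite[\S3]{Voe10}.
In case (E), (1) and (2) are the base change, \'etale excision and product formulas for Borel-Moore homology.
For (3), the class we construct is the fundamental class of the hypersurface, and this is how the functor from framed correspondences is defined \cite{EHKSY2}.
\end{proof}

\subsection{Injectivity}

In this subsection $H$ is an additive $\A^1$-invariant framed presheaf of abelian groups.
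We fix an affine $X\in\Sm_S$, a function $z$ on $X$, and a section $\alpha\in H(X)$ that vanishes on $X[1/z]$.
The first lemma is the standard moving argument on a relative curve.

\begin{lem}\label{lem:curve}
Let $U$ be affine and essentially smooth, and let $\varphi\colon\overline C\to\A^1_U$ be finite.
Let $C\subset\overline C$ be an open subscheme that is a smooth curve over $U$ with trivial $\Omega^1_{C/U}$.
Let $\Delta\colon U\to C$ be a section and $\psi\colon C\to X$ a map.
Suppose that $D=\overline C-C$ and $Z=\psi^{-1}V(z)$ are finite over $U$.
Suppose also that some $\delta\in\OO(\overline C)$ generates the ideal of $\Delta$ along $D\cup Z\cup\Delta$.
Then $(\psi\Delta)^*\alpha=0$.
\end{lem}
\begin{proof}
Choose $\delta'\in\OO(\overline C)$ equal to $\delta$ on $D$ and to $1$ on $Z$.
Choose a nonconstant monic polynomial $p$ over $\OO(U)$ such that $p(\varphi)$ vanishes on $D\cup Z\cup\Delta$.
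For $N\geq2$ put
\[
g_v:=(1-v)\delta+v\delta'+p(\varphi)^N .
\]
Substitute $-p(\varphi)^N$ into an integral equation of $(1-v)\delta+v\delta'$ over $\OO(U)[v,\varphi]$.
For large $N$ this gives a monic equation for $\varphi$ on $V(g_v)$, so $V(g_v)$ is finite over $U\times\A^1$.
It misses $D$, and hence $\langle g_0\rangle^*\alpha=\langle g_1\rangle^*\alpha$.
The right side is zero because $V(g_1)$ misses $Z$.
The scheme $V(g_0)$ is the disjoint union of $\Delta$ and a part missing $Z$.
So the left side is $(\psi\Delta)^*\alpha$, up to the automorphism given by a framing of the identity of $U$.
\end{proof}

The next lemma is a henselian version of the injectivity theorem in \cite{Dru}.
The contraction in its proof is that of \cite[\S6.7]{BLR}.

\begin{lem}\label{lem:inj}
Let $x\in X$, and suppose that $z$ vanishes at no generic point of the fiber of $X\to S$ through $x$.
Then $\alpha$ vanishes on the henselization $U=X^h_x$.
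\end{lem}
\begin{proof}
We may assume that $z(x)=0$.
Let $\Delta$ be the canonical section of $X\times U\to U$, and let $c=\Delta(x)$.
Choose \'etale coordinates $y_1,\dots,y_d$ over $U$ near $c$ that vanish on $\Delta$.
On the special fiber, $z$ is a nonzero power series in the $y_i$.
It remains nonzero under a suitable substitution $y_i=y_d^{N_i}$ for $i<d$.
These equations define an affine curve $C_0\supset\Delta$, \'etale over $\A^1_U$, on which $Z=V(z)$ is quasi-finite over $U$ at $c$.
Since $U$ is henselian, we can shrink $C_0$ so that $Z$ is local and finite over $U$ and the special fiber of $C_0$ is irreducible.

By Zariski's main theorem, $C_0$ is open in a finite $\PP^1_U$-scheme $C_1$.
Lift a closed point different from $c$ in the special fiber of $C_0$ to an effective Cartier divisor $D_\infty\subset C_0$, local and finite over $U$.
The modules $\H^1(C_1,\OO(mD_\infty))$ are successive quotients of a finitely generated module, so they stabilize.
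For large $m$ there is therefore a section of $\OO(mD_\infty)$ that generates it along $D_\infty$.
This section defines $\varphi\colon C_1\to\PP^1_U$ with $\varphi^{-1}(\infty)=mD_\infty$.
The map $\varphi$ is finite on the component of the special fiber that meets $C_0$, and constant on the other components.

Let $\nu\colon C_1\to C_2$ be the Stein factorization of $\varphi$.
Let $B$ be the union of $C_1-C_0$ and the closed set where $\varphi$ is not quasi-finite.
Then $B$ misses the special fiber of $C_0$, hence also $D_\infty$, $Z$ and $\Delta$.
The map $\nu$ identifies $C_1-B$ with $C_2-\nu(B)$.
Moreover $\nu(B)$ is proper over $U$ with finite special fiber, so it is finite over $U$.
Take for $\overline C$ the preimage of $\A^1_U$ in $C_2$, and put $C=\overline C-\nu(B)$.
The scheme $\nu(B)\cup Z\cup\Delta$ is semilocal, so the invertible ideal of $\Delta$ has a generator along it.
Now apply Lemma \ref{lem:curve}.
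\end{proof}

\section{Cancellation on henselian annuli}\label{sec:annuli}

In this section $S$ is local of dimension at most one.
Let $\pi$ be a parameter if $\dim S=1$, and let $\pi=0$ otherwise.
For an affine $X=\Spec(A)$ in $\Sm_S$, let $X^h=\Spec(A^h)$ be the henselization along $\pi$, and put $X^b=\Spec(A^h[1/\pi])$.
For $\lambda\in\{h,b\}$ and a presheaf $F$, set $F^\lambda(X)=F(X^\lambda)$.

\begin{lem}\label{lem:finite}
Let $(A,I)$ be a noetherian henselian pair.
Let $B$ be finite over the henselization along $I$ of an $A$-algebra of finite type.
If $B/IB$ is finite over $A/I$, then $B$ is finite over $A$.
\end{lem}
\begin{proof}
The ring $B$ is itself the henselization of a finite type algebra $B_0$, which we may take to be quasi-finite over $A$.
Embed $\Spec(B_0)$ as an open subscheme of a finite $A$-scheme.
Modulo $I$ its image is open and closed.
Lifting the idempotent gives a finite $A$-scheme that is an open neighborhood of $V(IB_0)$ in $\Spec(B_0)$.
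It is henselian along $I$, so it is $\Spec(B)$.
\end{proof}

\begin{defn}
For $m\geq1$ let
\[
A_m:=A^h[\pi t^j:|j|\leq m]\subset A^h[t^{\pm1}],
\]
and let $A_m^h$ be its henselization along $\pi$.
Put $P_m(X):=\Spec(A_m^h[1/\pi])$ if $\lambda=b$, and $P_m(X):=(\gm\times X)^h$ if $\lambda=h$.
\end{defn}

The schemes $P_m(X)$ are functorial in $X$ and pro-\'etale over $\gm\times X^\lambda$.
For $\lambda=b$ one should picture the annulus $|\pi|^{1/m}\leq|t|\leq|\pi|^{-1/m}$.

\begin{lem}\label{lem:limit}
We have $\lim_mP_m(X)=(\gm\times X)^\lambda$.
\end{lem}
\begin{proof}
Only $\lambda=b$ needs an argument.
Put $B=A^h[t^{\pm1}]$ and $I=\pi B$.
The union of the $A_m$ is $A_\infty=A^h+I$.
Since $I^2\subset\pi A_\infty\subset I$, the colimit $A_\infty^h$ of the $A_m^h$ is the henselization of $A_\infty$ along $I$.

The ring $B'=B\otimes_{A_\infty}A_\infty^h$ is ind-\'etale over $B$, and $B'/IB'=B/I$.
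By flatness $IB'=IA_\infty^h$ as nonunital rings.
By Gabber's criterion \cite[Tag 09XI]{Stacks}, whether a pair is henselian depends only on the ideal as a nonunital ring.
Hence $B'$ is the henselization of $B$ along $I$.
Finally $B'[1/\pi]=A_\infty^h[1/\pi]$, because $B[1/\pi]=A_\infty[1/\pi]$.
\end{proof}

\begin{defn}
The support $T$ of a correspondence $P_m(X)\to\gm\times Y$ is \emph{$m$-bounded} if the following holds.
\begin{itemize}
\item For $\lambda=b$: the elements $\pi^mf$ and $\pi^mf^{-1}$ are integral over $A_m^h$.
\item For $\lambda=h$: on $T$ modulo $\pi$, each of $f$ and $f^{-1}$ satisfies a monic equation $u^r+\sum_i a_iu^{r-i}=0$, where $a_i\in(A/\pi)[t^{\pm1}]$ has exponents in $[-im,im]$.
\end{itemize}
Let $F_m(X)$ be the spectrum of correspondences with $m$-bounded support.
In case (E) this means that the colimit is taken over such supports.
In case (F) we group complete the space of such correspondences.
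\end{defn}

Boundedness is preserved by finite unions, by base change in $X$, and by passing from $m$ to $m+1$.
Every support becomes bounded as $m$ grows.
Lemma \ref{lem:limit} therefore gives
\begin{equation}\label{eq:colim}
\operatorname*{colim}_mF_m(X)=c(\gm\times Y)^\lambda(\gm\times X).
\end{equation}

\begin{lem}\label{lem:cut}
If $T$ is $m$-bounded and $n>m^2$, then $T_n$ is finite over $X^\lambda$.
The operation $\rho_n$ defines a map of presheaves $F_m\to c(Y)^\lambda$.
\end{lem}
\begin{proof}
For $\lambda=h$, substitute $t^{\pm n}$ for $f^{\pm1}$ in the two equations.
As $n>m$, we obtain monic equations for $t$ and $t^{-1}$ over $A/\pi$.
So $T_n$ is finite modulo $\pi$, and Lemma \ref{lem:finite} applies.

For $\lambda=b$, choose a finite $A_m^h$-subalgebra $B\subset\OO(T_n)$ that contains $\pi^mf^{\pm1}$ and satisfies $B[1/\pi]=\OO(T_n)$.
For $0<j\leq m$ we have
\[
(\pi t^{\pm j})^n=\pi^{n-mj}(\pi^mf^{\pm1})^j\in\pi B.
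\]
Thus the generators of $A_m$ are nilpotent in $B/\pi$, and $B/\pi$ is finite over $A/\pi$.
By Lemma \ref{lem:finite}, $B$ is finite over $A^h$.

Now let $X'=\Spec(A')\to X$ be a morphism.
By Lemma \ref{lem:rho}(1), it remains to see that $P_m(X')\to P_m(X)\times_{X^\lambda}X'^\lambda$ is an isomorphism over $T_n$.
For $\lambda=b$, the ring $B\otimes_{A_m}A'_m$ is a quotient of $B\otimes_{A^h}A'^h$ by $\pi$-power torsion.
It is finite over $A'^h$, so it equals its henselization $B\otimes_{A_m^h}A_m'^h$.
Inverting $\pi$ gives the claim.
The case $\lambda=h$ follows in the same way.
\end{proof}

For the same reason, $P_m(X)\to\gm\times X^\lambda$ is an isomorphism over $V(t^n-t)$ and $V(t^n-1)$ when $n\geq2$.
Fix $q\in\Z$ and $\lambda$, and put
\[
M_r(X,Y):=\pi_q\big(C_*\,c(\gm^r\times Y)^\lambda\big)(\gm^r\times X).
\]
The external product with $\iota$, placed in any position, maps $M_r$ to $M_{r+1}$.

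\begin{thm}\label{thm:annuli}
\begin{itemize}
\item[(1)] The map $M_0(X,Y)\to M_1(X,Y)$ sending $a$ to $\iota\times a$ is injective.
\item[(2)] If $\phi\in M_1(X,Y)$ satisfies $\phi\times\iota\times\iota=\iota\times\phi\times\iota$ in $M_3(X,Y)$, then $\phi$ is in its image.
\end{itemize}
\end{thm}
\begin{proof}
By \eqref{eq:colim}, $M_1(X,Y)$ is the colimit of the groups $\pi_qC_*F_m(X)$.
The product $\iota\times a$ is supported on $\{f=t\}\cup\{f=1\}$, so it lifts canonically to every $F_m$.
For $n>m^2$, Lemma \ref{lem:rho} gives
\[
\rho_n(\iota\times a)=\big(\langle t^n-t\rangle-\langle t^n-1\rangle\big)\times a,
\]
where both divisors are taken on $\gm$.
On $\A^1$ the correspondences defined by these two monic polynomials are linearly homotopic.
The first acquires an extra component $\theta$ at $t=0$, which is a framing of the identity of $S$.
With $\epsilon:=-\theta$ we obtain
\begin{equation}\label{eq:eps}
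\rho_n(\iota\times a)=\epsilon a.
\end{equation}
The element $\epsilon$ is invertible and commutes with external products.
If $\iota\times a=0$, this already holds in some $\pi_qC_*F_m(X)$, and \eqref{eq:eps} gives $a=0$.
This proves (1).

For (2), lift $\phi$ to some $\pi_qC_*F_m(X)$.
View the hypothesis as an equality in $M_1(\gm^2\times X,\gm^2\times Y)$, with respect to the first factor $\gm$.
After increasing $m$, it holds at stage $m$.
Apply $\rho_n$ with $n>m^2$.
By Lemma \ref{lem:rho}(2), Lemma \ref{lem:cut} and \eqref{eq:eps},
\[
\rho_n(\phi)\times\iota\times\iota=\epsilon\,\phi\times\iota.
\]
Part (1) for the pair $(\gm\times X,\gm\times Y)$ lets us cancel the last $\iota$.
Hence $\phi=\iota\times\epsilon^{-1}\rho_n(\phi)$.
\end{proof}

\section{Suslin complexes vs.\ motivic localization}\label{sec:local}

We keep the notation of \S\ref{sec:annuli}, and we write $k$ for the residue field of $S$.
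Let $\Fr_n(X,Y)$ be the set of Voevodsky's framed correspondences of level $n$.
An element is a closed subset $Z\subset\A^n_X$, finite over $X$, together with a map from the henselization of $\A^n_X$ along $Z$ to $\A^n\times Y$ whose first component has zero set $Z$.
A framed presheaf of abelian groups restricts to a presheaf on these correspondences on which the suspension acts as the identity \cite[\S3.4]{EHKSY1}.
We call such a presheaf stable.

\begin{thm}[{\cite[Theorem 1.1]{GP}, \cite{Dru}}]\label{thm:shi}
Let $H_0$ be an additive, stable, $\A^1$-invariant presheaf of abelian groups on Voevodsky's framed correspondences over a field $k$.
Then the presheaves $\H^i(-,H_{0,\Nis})$ on $\Sm_k$ are $\A^1$-invariant.
\end{thm}

For perfect $k$ this is due to Garkusha and Panin, with later complements for finite fields and characteristic two; see \cite[\S1]{DKO}.
The imperfect case is \cite{Dru}.

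Call a presheaf \emph{special} if it inverts every \'etale map of affine schemes that is an isomorphism on special fibers.
The functor $F\mapsto F^h$ is the localization onto special presheaves.
It is compatible with framed transfers.
Indeed, forgetting transfers preserves colimits, and for such an \'etale map $Y'\to Y$ we have $c(Y')^h\simeq c(Y)^h$, because finite $X^h$-schemes are henselian along their special fibers.

\begin{lem}[cf.\ \cite{DKO}]\label{lem:descent}
Let $H$ be a special additive $\A^1$-invariant framed presheaf of abelian groups over $S$.
There is a presheaf $H_0$ as in Theorem \ref{thm:shi} such that $H(X)\cong H_0(X_k)$, naturally in affine $X$.
\end{lem}
\begin{proof}
A \emph{model} of $Y\in\Sm_k$ is an affine $\widetilde Y\in\Sm_S$ together with a vector bundle torsor $\widetilde Y_k\to Y$.
Models exist by the Jouanolou-Thomason construction and \cite[Tag 07M8]{Stacks}.
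A \emph{lift} of $\gamma\in\Fr_n(Y,Y')$ is an element of $\Fr_n(\widetilde Y^h,\widetilde Y')$ whose special fiber is compatible with $\gamma$.

Lifts exist.
Let $W$ be the henselization of $\A^n_{\widetilde Y^h}$ along the pull-back to $\widetilde Y_k$ of the support of $\gamma$.
The map $W_k\to\A^n\times Y'$ lifts to $\A^n\times\widetilde Y'_k$ because $W_k$ is affine.
It then extends to $W\to\A^n\times\widetilde Y'$, since maps to smooth affine schemes lift along henselian pairs \cite{Elk}.
The zero scheme of the first component is finite over $\widetilde Y^h$ by Lemma \ref{lem:finite}, and it is closed in $\A^n_{\widetilde Y^h}$ by Nakayama's lemma.
So we have a lift, and every lift arises from such a map out of $W$.

Any two lifts are homotopic.
Interpolate their special fibers linearly in the torsor $\widetilde Y'_k\to Y'$, and glue the result to the given lifts at $0,1\in\A^1$.
Then extend as above over $(\widetilde Y\times\A^1)^h$.

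Put $H_0(Y):=H(\widetilde Y)=H(\widetilde Y^h)$, and let $\gamma$ act through any lift.
A composite of lifts is a lift, so $H_0$ is a presheaf, independent of the models.
It inherits additivity, stability and $\A^1$-invariance from $H$.
Finally, an affine $X$ is a model of $X_k$.
\end{proof}

\begin{prop}\label{prop:special}
Let $F$ be a special framed presheaf of spectra.
Then $LF$ is special, and $\Omega^rC_*F\to\Omega^rLF$ is a local equivalence for all $r\geq0$.
\end{prop}
\begin{proof}
Apply Lemma \ref{lem:descent} to $H=\pi_qC_*F$.
Push-forward along a closed immersion is exact, so
\[
\H^i(X,H_{\Nis})=\H^i(X_k,H_{0,\Nis}).
\]
This presheaf is special, and it is $\A^1$-invariant by Theorem \ref{thm:shi}.
The descent spectral sequence converges because the cohomological dimension is finite.
It shows that $L_{\Nis}C_*F$ is special and $\A^1$-invariant, so it equals $LF$.

The fiber $N$ of $C_*F\to LF$ is framed, special, $\A^1$-invariant and locally zero.
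It suffices to show that $\Omega N$ is locally zero, since we can then iterate.
Let now $H=\pi_qN$ and $\alpha\in H(\gm\times X)$.
We may assume that $X_k$ is irreducible.

The section $\alpha$ vanishes on a Nisnevich neighborhood of the generic point of $\gm\times X_k$.
Since $H$ is special, $\alpha$ vanishes on $(\gm\times X)[1/g]$ for some $g\in\OO(X)[t]$ whose leading and constant coefficients are nonzero on $X_k$.
Let $z$ be the product of these two coefficients, and let $U=\gm\times X[1/z]$, with coordinate $s$ on $\gm$.
Apply Lemma \ref{lem:curve} to
\[
C=\gm\times U\subset\A^1_U,\qquad \psi(t,s,x)=(t,x),\qquad Z=V(g(t)),\qquad\delta=t-s.
\]
It shows that $\alpha$ vanishes on $\gm\times X[1/z]$.
By Lemma \ref{lem:inj} for the presheaf $H(\gm\times-)$, it vanishes on $\gm\times X^h_x$ for every $x\in X_k$.
At all other points, a special presheaf has zero stalks.
\end{proof}

If $\dim S=0$, every presheaf is special, so Proposition \ref{prop:special} applies to all framed presheaves.
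If $\dim S=1$, let $j\colon\eta\to S$ be the open subscheme where $\pi$ is invertible.
It is a finite disjoint union of Artin local schemes.
Put $F^\eta(X)=F(X_\eta)$, so that $F^b=(F^\eta)^h$.

\begin{prop}\label{prop:generic}
If $\dim S=1$ and $F$ is a framed presheaf, then $L(F^\eta)\simeq j_*L(F|_\eta)$.
\end{prop}
\begin{proof}
The right side is motivically local, and $j_*$ commutes with $C_*$.
So it suffices to show that $j_*N$ is locally zero, where $N$ is the fiber of $C_*(F|_\eta)\to L(F|_\eta)$.
By the case of dimension zero, $N$ is locally zero on $\Sm_\eta$.

A section $\alpha\in\pi_qN(X_\eta)$ therefore vanishes away from a nowhere dense closed subset $Z\subset X_\eta$.
The local ring of $X$ at a generic point of $X_k$ has dimension one, so no such point lies in the closure of $Z$.
Choose $z\in\OO(X)$ vanishing on $Z$ but at no generic point of $X_k$.
Lemma \ref{lem:inj} for $j_*\pi_qN$ shows that $\alpha$ vanishes in the stalks at all points of $X_k$.
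\end{proof}

\begin{cor}\label{cor:inverts}
For $\lambda\in\{h,b\}$, the functor $F\mapsto L(F^\lambda)$ inverts motivic equivalences of framed presheaves.
\end{cor}
\begin{proof}
By Proposition \ref{prop:special}, $L(F^h)$ is the reflection of $F$ onto the special motivically local presheaves.
So it depends only on $LF$.
For $\lambda=b$, combine this with Proposition \ref{prop:generic}.
\end{proof}

\section{The embedding theorem in dimension one}\label{sec:main}

\begin{thm}\label{thm:main}
Let $\dim S\leq1$, and let $\CC$ be of type (E), (V) or (F).
Then \eqref{eq:cancel} is an isomorphism for all $\mathscr C$ and $\mathscr D$ in $\Deff(\CC)$.
\end{thm}
\begin{proof}
We must show that $\mathscr D\to\Omega(\G\otimes\mathscr D)$ is an equivalence.
Both sides preserve colimits, since the motives of smooth schemes are compact generators.
So we may take $\mathscr D=LF$ with $F=c(Y)$.
Put $F_r=\G^{\otimes r}\otimes c(Y)$, a summand of $c(\gm^r\times Y)$.
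The map in question is $LF\to\Omega LF_1$, and it is induced by $a\mapsto\iota\times a$.
We can test it on stalks, so we may assume that $S$ is local.

We first show that
\begin{equation}\label{eq:piece}
L(F^\lambda)\to\Omega L(F_1^\lambda)
\end{equation}
is an equivalence for $\lambda\in\{h,b\}$.
By Proposition \ref{prop:special}, it suffices to show that $C_*F^\lambda\to\Omega C_*F_1^\lambda$ is a local equivalence.
It is injective on homotopy presheaves by Theorem \ref{thm:annuli}(1).

Let $\phi\in\pi_q\Omega C_*F_1^\lambda(X)$.
The classes $\phi\times\iota\times\iota$ and $\iota\times\phi\times\iota$ lie in $\pi_q\Omega^3C_*F_3^\lambda(X)$.
They differ by the cyclic permutation of the three factors $\G$, applied in the source and in the target.
This permutation is homotopic to the identity in the $S^1$-stable motivic category \cite[Lemma 4.4]{Voe98}.
So it acts trivially on $\Omega^3$ of any motivically local presheaf.
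It also acts trivially on $LF_3$, and hence on $L(F_3^\lambda)$ by Corollary \ref{cor:inverts}.
Thus the two classes agree in $\pi_q\Omega^3L(F_3^\lambda)(X)$.
By Proposition \ref{prop:special} they agree locally on $X$.
Theorem \ref{thm:annuli}(2) now shows that $\phi$ is locally in the image.
This proves that \eqref{eq:piece} is an equivalence.

If $\dim S=0$, then $F^h=F$ and we are done.
If $\dim S=1$, consider the square
\[
\begin{array}{ccc}
F&\longrightarrow&F^\eta\\
\downarrow&&\downarrow\\
F^h&\longrightarrow&F^b.
\end{array}
\]
On stalks at points of the special fiber, its vertical maps are equivalences.
On all other stalks, its horizontal maps are equivalences.
So it becomes cartesian after applying $L$, and so does the square for $F_1$.
The map $LF\to\Omega LF_1$ is therefore the pull-back of the corresponding maps at the other three corners.
At $h$ and $b$ these are the equivalences \eqref{eq:piece}.
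At $\eta$ the map is an equivalence by Proposition \ref{prop:generic} and the case of dimension zero.
\end{proof}

\begin{cor}\label{cor:embedding}
Let $\dim S\leq1$.
The suspension functor from $\Deff(\CC)$ to its $\G$-stabilization is fully faithful.
In the framed case it is an equivalence onto $\SH^{\mathrm{eff}}(S)$.
\end{cor}
\begin{proof}
The stabilization is computed by $\G$-spectra, because the cyclic permutation of $\G^{\otimes3}$ is trivial.
By Theorem \ref{thm:main}, every suspension spectrum is an $\Omega$-spectrum, which gives the first claim.
In the framed case the stabilization is $\SH(S)$ \cite[Theorem 18]{Hoy}.
The image is then the localizing subcategory generated by the smooth schemes.
\end{proof}

\section{A counterexample in dimension two}\label{sec:counter}

\subsection{A twisted class}

Over $\Z[x,y]$, let $W$ be obtained by gluing
\begin{align*}
W_0&=\{y=xt,\ \ w^2+tw+x(1+t^5)=0\},\\
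W_\infty&=\{x=yt',\ \ w'^2+t'w'+y(1+t'^5)=0\}
\end{align*}
along $t'=1/t$ and $w'=w/t^2$.
It is a double cover of the blow-up of $V(x,y)$, so it is proper over $\Z[x,y]$.
It resolves the singularity $z^2+xyz+x^5+y^5=0$ at the origin.
Let $\tau\colon W\to\PP^1$ be the map given by $t$.
The fiber over $V(x,y)$ consists of two projective lines, $\Lambda^+=\{w=0\}$ and $\Lambda^-=\{w=-t\}$, which meet at $\tau=0$ and $\tau=\infty$.

Remove these two nodes, and consider the function equal to $1$ on $\Lambda^+$ and to $0$ on $\Lambda^-$.
Its Mayer-Vietoris boundary is a class
\[
\kappa\in\H^1(\Lambda^+\cup\Lambda^-,\Z).
\]
Over any residue field, $\kappa$ generates this infinite cyclic group.

Let $X_0=\{y=xt\}$, and let $Q=V(x,t)\subset D=V(x)\subset X_0$.
Let $N\subset W_0-\Lambda^-$ be the open subscheme where $2w+t$ is invertible, and put $V=N[1/x]$.
The map $N\to X_0-Q$ is \'etale, and it is an isomorphism over $D-Q$.
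The scheme $V$ is \'etale over $\Z[x,y]$.

Now let $S'\subset S$ be an affine open subscheme with two functions $x,y$, and base change these schemes to $S'$.
For an \'etale scheme $U$, write $\SS[U]$ for the sheaf of spectra it represents on the small Nisnevich site.
On $X_0$, excision and two connecting maps give
\begin{equation}\label{eq:xi0}
\frac{\SS[X_0]}{\SS[X_0-Q]}\to\frac{\SS[X_0-Q]}{\SS[X_0-D]}[1]\simeq\frac{\SS[N]}{\SS[V]}[1]\to\SS[V][2].
\end{equation}
This is a class in $\H^2_Q(X_0,\SS[V])$.
The push-forward of $\SS[V]$ along $X_0\subset\A^1_{S'}$ is $\SS[\A^1_V]/\SS[\A^1_V-X_0]$.
The function $t-y/x$ maps it to $\T\wedge V_+$.
Enlarging the support from $Q$ to $\{t=0\}$, we obtain a morphism
\[
\xi\colon\T\wedge S'_+\to\T\wedge V_+[2]
\]
in the $S^1$-stable motivic category of $S$.
No transfers are involved, and the construction commutes with base change.

\begin{lem}\label{lem:detect}
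Let $Y$ be a connected regular surface with a map to $W_{S'}$.
Suppose that the reduced preimage $B$ of $V(x,y)$ is a strict normal crossing divisor, and that $\kappa$ pulls back to a nonzero class in $\H^1(B,\Z)$.
Then the image of $\xi$ in $\DMeff(Y)$ is nonzero.
\end{lem}
\begin{proof}
Let $B_i$ be the components of $B$, let $B_{ij}$ be their intersections, and let $j\colon Y-B\to Y$ be the inclusion.
On $\Sm_Y$ consider the complex of push-forwards
\[
\mathscr A:=\Big(\mathbb G_{m,Y}\to\bigoplus_i\mathbb G_{m,B_i}\to\bigoplus_{i<j}\mathbb G_{m,B_{ij}}\Big),
\]
with its first term in cohomological degree $-1$.
Its terms have transfers given by norms.
A norm is the determinant of multiplication on a perfect complex, so it commutes with restriction of cycles.
Hence the differentials respect transfers.
On regular schemes the cohomology of $\gm$ is $\A^1$-invariant and vanishes above degree one.
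So $\mathscr A$ lies in $\DMeff(Y)$.
For $p\colon\PP^1_Y\to Y$, taking degrees of line bundles term by term gives a map
\[
\deg\colon Rp_*\mathscr A\to\Big(\Z_Y\to\bigoplus\Z_{B_i}\to\bigoplus\Z_{B_{ij}}\Big)\simeq j_!\Z .
\]

The open subscheme $Y_V=V\times_WY$ of $Y-B$ is also open and closed in $V\times_{S'}Y$.
Over it we have $\mathscr A=\gm[1]$.
Project onto $Y_V$ and apply the standard map $\T\to\gm[1]$.
This gives a map $\T\otimes M(V\times_{S'}Y)\to\mathscr A$.
We compute the image of $\xi$ under the resulting composite
\begin{equation}\label{eq:detect}
\H^2_{\{t=0\}}(\A^1_Y,\mathscr A)\to\H^2(\PP^1_Y,\mathscr A)\xrightarrow{\deg}\H^2(Y,j_!\Z)\cong\H^1(B,\Z).
\end{equation}
The last isomorphism holds because $\Z$ has no higher cohomology on a normal scheme.

Over $Y_V$, the pull-back of $X_0$ is the graph of $\tau$.
Write $\gamma\colon Y\to\PP^1_Y$ for this graph.
After the projection onto $Y_V$, our class is therefore $\gamma_*$ of a class $\xi_Y\in\H^2_{\{\tau=0\}}(Y,\Z[Y_V])$.
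Here $\xi_Y$ is obtained by pulling back \eqref{eq:xi0} to $Y_0=\tau^{-1}(\A^1)$ and projecting.
The composite
\[
\Z[Y_V]=Rp_*\gamma_*\Z[Y_V]\to Rp_*\mathscr A\to j_!\Z
\]
is determined by its restriction to $Y_V$, where it is the degree of the graph.
Up to sign it is thus the inclusion.
So \eqref{eq:detect} sends $\xi$ to the image of $\pm\xi_Y$ in $\H^2(Y,j_!\Z)$.

Let $B^\pm$ be the preimages in $B$ of the lines $\Lambda^\pm$ with their nodes removed.
The middle sheaf in \eqref{eq:xi0} pulls back to $\Z_{B^+}\oplus\Z_{B^-}$.
Projecting onto $Y_V$ retains only the open and closed part $N\times_WY$ of $N\times_{X_0}Y_0$.
This part is an open subscheme of $Y$ that meets $B$ in $B^+$.
Hence the last map in \eqref{eq:xi0} becomes the projection onto $\Z_{B^+}$, followed by the connecting map of $j_!\Z\to\Z_Y\to\Z_B$.
The first map in \eqref{eq:xi0} takes the boundary at $\tau=0$.
So the image of $\xi$ in $\H^1(B,\Z)$ is, up to sign, the boundary of the characteristic function of $B^+$.
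This is the pull-back of $\kappa$.
\end{proof}

\subsection{Failure of cancellation}

\begin{lem}\label{lem:vanish}
Let $S_0$ be the spectrum of a complete normal local domain of dimension two, and let $V_0$ be an affine \'etale $S_0$-scheme.
Then $\Hom_{\DMeff(S_0)}(\Z,M(V_0)[2])=0$.
\end{lem}
\begin{proof}
For a finite $S_0$-scheme $K$, let $\Z_K$ be the sheaf $X\mapsto\H^0(X\times K,\Z)$.
Finite push-forward is exact, so the cohomology of $\Z_K$ on $X$ is $\H^*(X\times K,\Z)$.
If $K$ is normal, this is concentrated in degree zero and $\A^1$-invariant.

Let $\overline V$ be the normalization of $S_0$ in $V_0$, and let $C=\overline V-V_0$.
The group $\Cor_{S_0}(X,V_0)$ is free on the components of $X\times V_0$ that are finite over $X$.
These are the components of the normal scheme $X\times\overline V$ that miss $X\times C$.
So we have an exact sequence of sheaves
\[
0\to\Z_{\mathrm{tr}}(V_0)\to\Z_{\overline V}\to\Z_C\to0.
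\]
The scheme $C$ has dimension at most one.
Let $C'$ be its normalization, and let $C_0$ and $C_0'$ be the reduced schemes of closed points of $C$ and $C'$.
Then the sequence
\[
0\to\Z_C\to\Z_{C'}\oplus\Z_{C_0}\to\Z_{C_0'}\to0
\]
is exact, as one sees on stalks.
Thus $\Z_{\mathrm{tr}}(V_0)$ has $\A^1$-invariant cohomology.
The group in the statement is therefore $\H^2(S_0,\Z_{\mathrm{tr}}(V_0))$, which vanishes because $S_0$ is henselian.
\end{proof}

\begin{thm}\label{thm:counter}
Let $\dim S\geq2$.
Suppose that $\CC$ admits a sum-preserving symmetric monoidal functor to $\Cor_S$ that is compatible with graphs.
For a suitable choice of $S'$, $x$ and $y$, the image of $\xi$ in $\Deff(\CC)$ is not of the form $\T\otimes\psi$ with $\psi\colon M(S')\to M(V)[2]$.
\end{thm}

The hypothesis holds in cases (V) and (F).
It holds for Milnor-Witt correspondences when $S$ is essentially smooth over a field or a Dedekind domain.
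Indeed, $\H\Z$ is then effective and zero-truncated, so there is a ring map $\H\widetilde\Z\to\H\Z$, and $\Cor_S^{\H\Z}=\Cor_S$ by \cite{EHKSY2}.

\begin{proof}
Choose an integral closed subscheme of $S$ with a local ring $R$ of dimension two.
Choose a system of parameters $x,y$ of $R$ that comes from functions on an affine open $S'\subset S$.
If $R$ has mixed characteristic $(0,p)$, take $x=p$.
Let $S_0$ be the normalization of a two-dimensional irreducible component of $\Spec(\widehat R)$.
By Cohen's structure theorem, $S_0$ is finite over a complete regular local scheme $S_1$ with regular parameters $x,y$.

Suppose that $\xi=\T\otimes\psi$.
Pass to $\DMeff(S)$ and then to $\DMeff(S_0)$, using the symmetric monoidal base change functor \cite[\S11]{CD}.
By Lemma \ref{lem:vanish}, $\psi$ becomes zero, and hence so does $\xi$.
We will contradict Lemma \ref{lem:detect}.

The scheme $W_1=W\times_{\Z[x,y]}S_1$ is regular.
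Along the special fiber it is \'etale over the blow-up of $S_1$ except at the two nodes, and there its equation has the linear term $x$ or $y$.
Take an irreducible component of $W_1\times_{S_1}S_0$ that dominates $W_1$.
By resolution of surfaces \cite{Lip} and further blow-ups of points, it has a regular proper birational model $Y$ whose reduced special fiber $B$ has strict normal crossings.

Let $\ell$ be a prime larger than the degree of $Y\to W_1$.
The class $\kappa$ defines a connected \'etale $\Z/\ell$-cover of the special fiber of $W_1$.
By proper base change it extends to a connected, hence integral, cover of $W_1$.
This cover cannot split over the function field of $Y$, because $\ell$ exceeds the degree.
By proper base change again, it does not split over $B$.
So $\kappa$ is nonzero in $\H^1(B,\Z)$, and $\xi$ is nonzero in $\DMeff(Y)$ by Lemma \ref{lem:detect}.
Since $Y\to S$ factors through $S_0$, this is a contradiction.
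\end{proof}

Together with Corollary \ref{cor:embedding}, this gives the following.

\begin{cor}
The functor $\DMeff(S)\to\mathrm{DM}(S)$ is fully faithful if and only if $\dim S\leq1$.
The functor from framed motivic $S^1$-spectra to $\SH^{\mathrm{eff}}(S)$ is an equivalence if and only if $\dim S\leq1$.
If $S$ is essentially smooth over a field or a Dedekind domain, the first statement also holds for Milnor-Witt motives.
\end{cor}

\begin{footnotesize}

\end{footnotesize}
\end{document}
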